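\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbf G}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\epsilon}
\newcommand{\Rp}{R^{\mathrm{pol}}}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gal}{Gal}

\title[Eigensystem Counts and Big Hecke Algebras]{Counts of Eigensystems and the Dimension of Big Hecke Algebras of Definite Unitary Groups}
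\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every irreducible component of the big $p$-adic Hecke algebra of a definite unitary group has at least the dimension conjectured by Emerton, and exactly that dimension as soon as one place above $p$ splits in the CM field. In the latter case, automorphic points are Zariski dense in a union of components of the polarized deformation space. Nothing is assumed about the size or ramification of $p$, the tame level, or the residual representation. The proof does not use eigenvarieties: uniform bounds on fixed vectors produce many classical eigensystems, and the determinant method shows that these cannot fit into a space of smaller dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a CM field whose totally real subfield $F^+$ has degree $f$, and let $G$ be the unitary group of a totally positive definite Hermitian space of dimension $n$ over $F$. Fix a prime $p$ and a tame level $K^p=\prod_{v\nmid p}K_v$. Put
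\[
g=fn^2,\qquad u=f\,\frac{n(n-1)}2,\qquad b=g-u=f\,\frac{n(n+1)}2 .
\]
These are the dimensions of $\G=\mathrm{Res}_{F^+/\Q}G$, of its flag variety, and of a Borel subgroup of $\G_\C$. The supply of systems of Hecke eigenvalues on $G$ can be measured in three ways, each expected to be governed by $b$:
\begin{itemize}
\item[(i)] the Krull dimension of the big Hecke algebra $\T$,
\item[(ii)] the size of the Zariski closure of the automorphic points in a Galois deformation space,
\item[(iii)] the number of classical eigensystems of fixed weight and level $p^\ell$.
\end{itemize}
We estimate (iii) using a uniform bound on fixed vectors. We then show by a Diophantine argument that counts of this kind control (i), and through it (ii).

\subsection{Three measures of size}

\subsubsection{Hecke Algebra Dimension}
Let $S$ be a finite set of finite places of $F^+$ containing those above $p$, those ramified in $F$, and those where $K_v$ is not hyperspecial. Call a finite place $w$ of $F$ \emph{good} if it lies over a place $v\notin S$ that splits in $F$. Then $G(F^+_v)=\GL_n(F_w)$, and we have the usual Hecke operators $T_w^{(1)},\dots,T_w^{(n)}$. They act on functions on the profinite set
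\[
\mc X=\G(\Q)\backslash\G(\A^\infty)/K^p .
\]
The \emph{big Hecke algebra} $\T$ is the inverse limit, over compact open $K_p\subset\G(\Q_p)$, of the $\Z_p$-algebras that they generate on $C(\mc X/K_p,\Z_p)$. It is a finite product of complete Noetherian local rings. Emerton has predicted the dimension of such algebras for all reductive groups. For $G$ the prediction is:

\begin{conj}[{\cite[\S3.1]{Eme14}}]\label{conj}
Each local factor of $\T$ has Krull dimension $1+b$.
\end{conj}

Varying the weight accounts for only $fn$ of these $b$ directions.

\subsubsection{Density of Automorphic Points}
The ring $\T$ is a quotient of a ring $\Rp$ parameterizing polarized Galois pseudorepresentations (\S\ref{ss:galois}), whose expected dimension is also $1+b$. Gouv\^ea and Mazur \cite{GM98} introduced the ``infinite fern'' to prove that modular points are dense in unobstructed deformation spaces for $\GL_2/\Q$, and B\"ockle \cite{Boc01} extended their theorem. For unitary groups, Chenevier \cite{Che11} treated $n=3$, and Hellmann--Margerin--Schraen \cite{HMS22} treated general $n$ under Taylor--Wiles hypotheses; see also \cite{All19}. The closest earlier result is that of Hernandez--Schraen \cite{HS22}. They remove the Taylor--Wiles hypotheses and obtain density in a union of components, for unitary groups that are split and unramified at $p$. All of these arguments use the refinements of crystalline points and the geometry of eigenvarieties.

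A second route to Conjecture \ref{conj} goes through the Gelfand--Kirillov dimension of eigenspaces in completed cohomology, which is expected to be $u$; see \cite{GN22}. There is a general bound $<2u$ in \cite{DPS23}, and the sharp bound for $\GL_2$ and quaternion algebras is proved in \cite{Sor26}.

\subsubsection{Counts of Eigensystems}
The space of automorphic forms of fixed weight and principal level $p^\ell$ has dimension $\asymp p^{g\ell}$. To count eigensystems one must know how many forms a single representation can contribute. This is supplied by a theorem of Dalal, Gerbelli-Gauthier and Marshall, which builds on the supercuspidal case in \cite{MS19}.

\begin{thm}[{\cite[Thm 1.2.1]{DGM25}}]\label{thm:DGM}
Let $E$ be a $p$-adic field with uniformizer $\varpi$ and residue field of size $q$, and let $\eps>0$. For all smooth irreducible representations $\pi$ of $\GL_n(E)$ and all $m\ge1$,
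\[
\dim\pi^{1+\varpi^mM_n(\mc O_E)}\ll_{\eps,n,E}q^{m(d_{GK}(\pi)+\eps)},
\]
where $d_{GK}(\pi)\le n(n-1)/2$ is the Gelfand--Kirillov dimension of $\pi$.
\end{thm}

When $G$ is split at $p$, an eigenspace therefore has dimension at most about $p^{u\ell}$, and there are at least about $p^{b\ell}$ eigensystems. What matters is that the constant does not depend on $\pi$.

\subsection{Results}

\begin{thm}[Theorems \ref{thm:lower} and \ref{thm:upper}]\label{thm:main}
Every irreducible component of $\Spec\T$ has dimension at least $1+b$. If at least one place of $F^+$ above $p$ splits in $F$, then every irreducible component has dimension exactly $1+b$. In particular, Conjecture \ref{conj} holds in that case.
\end{thm}

The prime $p$ may be $2$, may divide $n$, and may ramify in $F$. The residual representations may be reducible. At the non-split places above $p$, the group $G$ need not be quasi-split.

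\begin{cor}[Theorem \ref{thm:upper}]
If a place of $F^+$ above $p$ splits in $F$, then $\Spec\T$ is a union of irreducible components of $\Spec\Rp$. The automorphic points of any fixed regular weight, together with their Galois conjugates, are Zariski dense in it.
\end{cor}

The relation between (i) and (iii) takes the following quantitative form.

\begin{thm}[Corollary \ref{cor:count}]\label{thm:count}
Suppose that all places of $F^+$ above $p$ split in $F$. Fix a nonempty finite Galois-stable set of regular weights, and let $\Sigma_\ell$ be the set of eigensystems with these weights and principal level $p^\ell$. For every irreducible component $Z$ of $\Spec\T$ and all large $\ell$,
\[
p^{\ell(b-\eps)}\ll|\Sigma_\ell\cap Z|\ll\ell^b\,p^{\ell b}.
\]
A proper closed subset of $Z$ contains $O(p^{\ell(b-1/b+\eps)})$ points of $\Sigma_\ell$.
\end{thm}

In Section \ref{sec:eigenspace}, we use Theorem \ref{thm:DGM} to place $\gg p^{\ell(b-\eps)}$ eigensystems on each component. When $G$ is not split at $p$, that theorem does not apply. We then replace locally constant functions by polynomials of growing degree, and Weyl's dimension formula gives a uniform bound with the same exponent $u$. This variant works for every $p$.

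In Section \ref{sec:independence}, we show that these eigensystems are already linearly independent on Hecke operators of polynomial size. The method is that of the effective multiplicity one theorems of \cite{DK00,Bru06}.

Section \ref{sec:determinant} contains the main step, a form of the determinant method of Bombieri--Pila \cite{BP89} and Heath-Brown \cite{HB02}. We build from Hecke eigenvalues a nonzero determinant whose square is a rational number of small height. If many eigensystems lay on a component of small dimension, this number would be divisible by too large a power of $p$. We do not know of an earlier use of this method for Hecke algebras.

Finally, Section \ref{sec:upper} proves the upper bound along established lines. We find a supercuspidal point on each component, an idea taken from Emerton--Pa\v sk\=unas \cite{EP20}. We then bound its tangent space as in \cite{All16,HS22}, using the vanishing of adjoint Selmer groups \cite{NT23,Tho22}.

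We use the endoscopic classification for unitary groups \cite{Mok15,KMSW14}, with the multiplicity formula needed only for generic parameters. The inputs left open in those works are supplied by the preprints \cite{AGIKMS,HD26}.

\subsection{Generalizations}
If no place above $p$ splits in $F$, we prove only the lower bound. What is missing is a point with irreducible Galois representation on each component. We also do not prove that every component of $\Spec\Rp$ is automorphic.

The lower bound uses three properties of $G$: that $\T$ is Noetherian, the eigenspace bound of Proposition \ref{prop:eigenspace}, and the independence statement of Proposition \ref{prop:independence}. We expect all three to hold for the other definite classical groups, but do not treat them here. Groups without discrete series appear to need a different idea, since the determinant method says nothing about torsion classes.

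\subsubsection*{Notational Conventions}
We fix $\overline\Q\subset\C$ and an isomorphism $\C\cong\overline\Q_p$, and normalize the valuation by $v_p(p)=1$. The residue field at $w$ has size $q_w$. For a squarefree product $\mf a$ of good primes, $T_{\mf a}=\prod_{w\mid\mf a}T_w^{(1)}$. Implied constants may depend on $G$, $p$, $K^p$, $S$, $\eps$, and on any fixed weight, element or prime of $\T$ under discussion.

\section{Background}

\subsection{The Iwasawa Algebra}
Choose an $\mc O_F$-lattice in the Hermitian space that is stable under $K^p$ and self-dual at the split places above $p$. A $\Z$-basis gives an embedding $\G\subset\mathrm{SL}_N$ with $N=2fn$. Fix a large integer $a$ and set
\[
K(\ell)=\G(\Q_p)\cap(1+p^{a+\ell}M_N(\Z_p)),\qquad K=K(0).
\]
Then $K$ is a uniform pro-$p$ group of dimension $g$, and $K(\ell)$ is its subgroup of $p^\ell$-th powers, of index $p^{g\ell}$. The group $K(\ell)$ is a product over $v\mid p$. If $v=w\bar w$ splits, the factor at $v$ is $1+p^{a+\ell}M_n(\mc O_w)$.

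Since $\G(\mathbb R)$ is compact, $\G(\Q)$ is discrete in $\G(\A^\infty)$. Since $K$ is torsion-free, the groups $y^{-1}\G(\Q)y\cap K^pK$ are trivial. Thus $K$ acts freely on $\mc X$. Choose representatives $y_1,\dots,y_h\in\G(\A^\infty)$ for its orbits, so that $C(\mc X,\Z_p)=C(K,\Z_p)^h$.

Let $\Lambda=\Z_p[[K]]$ act on $C(K,\Z_p)$ by left translation. The Hecke operators commute with right translation by $K$, so they are given by matrices over $\Lambda$. This identifies $\T$ with a closed commutative subring of $M_h(\Lambda)$. In particular $\T$ is $p$-torsion-free. The kernel of the reduction $\T\to M_h(\F_p)$ is topologically nilpotent, so $\T$ is a finite product of local rings.

Part (2) of the next lemma goes back to Harris \cite{Har79}.

\begin{lem}\label{lem:iwasawa}
Let $I$ be the augmentation ideal of $\F_p[[K]]$.
\begin{enumerate}
\item $I^{gp^\ell}$ annihilates $C(K/K(\ell),\F_p)$.
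\item If $\phi\in I^j\setminus I^{j+1}$, its kernel on $C(K/K(\ell),\F_p)$ has dimension at most $jp^{(g-1)\ell}$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[Thm 7.24]{DDMS}, $\mathrm{gr}_I\F_p[[K]]=\F_p[\xi_1,\dots,\xi_g]$, where the $\xi_i$ are the symbols of $\kappa_i-1$ for generators $\kappa_i$ of $K$. As $(\kappa_i-1)^{p^\ell}=\kappa_i^{p^\ell}-1$, comparing dimensions gives
\[
\mathrm{gr}_I\F_p[K/K(\ell)]=\F_p[\xi_1,\dots,\xi_g]/(\xi_1^{p^\ell},\dots,\xi_g^{p^\ell}).
\]
This proves (1). Let $\xi^\beta$ be the leading monomial of the symbol of $\phi$ in some monomial order, so that $|\beta|=j$. The graded cokernel of $\phi$ is spanned by the monomials with exponents less than $p^\ell$ that are not divisible by $\xi^\beta$. There are at most $\sum_i\beta_ip^{(g-1)\ell}$ of these, which proves (2).
\end{proof}

\subsection{Algebraic Automorphic Forms}
A \emph{coefficient space} is a finite-dimensional subspace $U\subset\Q[\G]$ stable under left and right translation. Over $\C$ it is a sum of spaces $V_\lambda^\vee\otimes V_\lambda$ over a Galois-stable set of highest weights, which we call the weights of $U$. A weight is \emph{regular} if $\lambda_{\tau,1}>\dots>\lambda_{\tau,n}$ at every real place $\tau$ of $F^+$. We call $U$ regular if all its weights are.

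Let $P_k\subset\Q[\G]$ be the coefficient space of polynomials of degree at most $k$ in the matrix entries. Regularity is Galois-invariant, so $P_k=P_k^{\mathrm{reg}}\oplus P_k^{\mathrm{sing}}$ over $\Q$.

\begin{dfn}
Let $\G$ act on $U$ by $(\gamma P)(y)=P(\gamma^{-1}y)$. We define
\[
\mc A(U,\ell)=\{\varphi:\G(\A^\infty)/K^pK(\ell)\to U \;:\; \varphi(\gamma y)=\gamma\varphi(y)\text{ for }\gamma\in\G(\Q)\}.
\]
\end{dfn}

This is a $\Q$-vector space of dimension $hp^{g\ell}\dim U$ with an action of the Hecke operators. Evaluating $\varphi(y^\infty)$ at $y_\infty$ gives
\begin{equation}\label{eq:complex}
\mc A(U,\ell)\otimes\C\cong\bigoplus_\pi\pi_\infty\otimes(\pi^\infty)^{K^pK(\ell)},
\end{equation}
where $\pi$ runs over the irreducible summands of $L^2(\G(\Q)\backslash\G(\A))$ whose weight is a weight of $U$. Evaluating $\varphi(y)$ at $y_p$ instead gives
\begin{equation}\label{eq:padic}
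\mc A(U,\ell)\otimes\Q_p\cong W(U,\ell)^h,\qquad W(U,\ell)=C(K/K(\ell),\Q_p)\otimes_\Q U .
\end{equation}
Here $W(U,\ell)$ embeds in $C(K,\Q_p)$ by multiplication of functions, since $K(\ell)$ is Zariski dense in $\G$. Both isomorphisms commute with the Hecke operators.

By \eqref{eq:complex}, the Hecke operators are simultaneously diagonalizable. Let $\Sigma(U,\ell)$ be the set of their systems of eigenvalues, and let $\mu(x)$ be the dimension of the eigenspace of $x\in\Sigma(U,\ell)$. The set $\Sigma(U,\ell)$ and the function $\mu$ are invariant under $\Gal(\overline\Q/\Q)$. By \eqref{eq:padic}, each $x$ extends to a continuous homomorphism $\T\to\overline\Z_p$. We say that $x$ lies on a closed subset of $\Spec\T$ if its kernel does.

\begin{lem}\label{lem:basic}
Let $U\subset P_k$ be a coefficient space and let $x\in\Sigma(U,\ell)$.
\begin{enumerate}
\item $(\Nm\mf a)^kx(T_{\mf a})$ is an algebraic integer of absolute value at most $(\Nm\mf a)^{k+n}$.
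\item If $z$ lies in the Jacobson radical of $\T$, then $v_p(x(z))\ge1/(ghp^\ell)$.
\item The kernel of a nonzero $\phi\in\Lambda$ on $W(U,\ell)$ has dimension $O_\phi(p^{(g-1)\ell}\dim U)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U_\Z$ be the lattice of elements of $U$ represented by integral polynomials of degree at most $k$. Its completion $U_{\widehat\Z}$ is stable under $K^pK$. The forms with $\varphi(y)\in yU_{\widehat\Z}$ for all $y$ make up a lattice in $\mc A(U,\ell)$. Every $\gamma$ in the double coset defining $T_w^{(1)}$ satisfies $q_w\gamma^{-1}\in M_N(\widehat\Z)$, so $q_w^kT_w^{(1)}$ preserves this lattice. The double coset has at most $q_w^n$ cosets, which bounds the eigenvalues on the unitary representations in \eqref{eq:complex}. This proves (1).

Next consider the $\Lambda$-stable lattice $L=C(K/K(\ell),\Z_p)\otimes U_\Z$ in $W(U,\ell)$. Elements of $K$ are congruent to $1$ modulo $p$, so they act trivially on $U_\Z/p$. Hence $L/pL$ is a sum of $\dim U$ copies of $C(K/K(\ell),\F_p)$.

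For (2), the image of $z$ in $M_h(\F_p)$ is nilpotent, so the entries of $z^h$ lie in the maximal ideal of $\Lambda$. By Lemma \ref{lem:iwasawa}(1), $z^{ghp^\ell}$ maps $L^h$ into $pL^h$.

For (3), divide $\phi$ by a power of $p$ so that it is nonzero modulo $p$, and apply Lemma \ref{lem:iwasawa}(2) to $L/pL$.
\end{proof}

\subsection{Base Change and Galois Representations}\label{ss:galois}
Let $\Gamma_{F,S}$ and $\Gamma_{F^+,S}$ be the Galois groups of the maximal extensions of $F$ and $F^+$ unramified at the finite places outside $S$. Write $c$ for complex conjugation and $\chi_p$ for the cyclotomic character.

\begin{thm}\label{thm:BC}
Let $\pi$ be an automorphic representation of $G$ of regular weight with $(\pi^\infty)^{K^p}\ne0$. There is an isobaric sum $\Pi=\sigma_1\boxplus\dots\boxplus\sigma_r$ on $\GL_n(\A_F)$ of distinct conjugate self-dual cuspidal representations with the following properties.
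\begin{enumerate}
\item $\Pi$ is tempered at every place, and each $\pi_v$ lies in the $L$-packet attached to $\Pi_v$. These packets have at most $2^n$ elements. The archimedean packets are singletons, and $\pi_v\cong\Pi_w$ if $v=w\bar w$ splits. For $v\notin S$, $\Pi_v$ is unramified and $\pi_v$ is the only $K_v$-spherical member of its packet.
\item $\pi$ has multiplicity one in $L^2(\G(\Q)\backslash\G(\A))$.
\item There is a continuous semisimple $\rho:\Gamma_{F,S}\to\GL_n(\overline\Q_p)$ with $\rho^c\cong\rho^\vee\otimes\chi_p^{1-n}$. It is de Rham with distinct Hodge--Tate weights. At every finite place $w$, its Frobenius-semisimplified Weil--Deligne representation corresponds to $\Pi_w|\det|^{(1-n)/2}$.
\end{enumerate}
\end{thm}

\begin{proof}
The representation $\pi$ has an Arthur parameter with the same infinitesimal character \cite{KMSW14,Shi24}. A nontrivial Arthur $\mathrm{SL}_2$ would force two entries of $\lambda_\tau$ to be equal, so the parameter is generic. Each $\sigma_i$ is regular algebraic up to a twist by a conjugate self-dual character. It is therefore tempered \cite{Car12} and has a Galois representation, which gives (3); see \cite[Thm 2.1.1]{BLGGT} and \cite{Car12,Car14}. Parts (1) and (2) are then the local classification and the multiplicity formula for generic parameters in \cite{KMSW14}; see also \cite{CZ}.
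\end{proof}

If $x$ is the eigensystem of $\pi$ and $w$ is good, the geometric Frobenius at $w$ has characteristic polynomial
\begin{equation}\label{eq:charpoly}
\sum_{j=0}^n(-1)^jq_w^{j(j-1)/2}\,x(T_w^{(j)})\,X^{n-j}
\end{equation}
under $\rho$, where $T_w^{(0)}=1$. Good primes have density one among the primes of $F$. By the Chebotarev theorem, $x$ determines $\rho$, and by strong multiplicity one it determines $\Pi$. We write $\rho_x$ and $\Pi_x$.

Fix from now on a nonzero regular coefficient space $U_0$. By Lemma \ref{lem:basic}(3), $\T$ acts faithfully on $\bigcup_\ell W(U_0,\ell)^h$. Hence $\T$ is reduced and $\bigcup_\ell\Sigma(U_0,\ell)$ is Zariski dense in $\Spec\T$. By \cite[Ex.~2.32]{Che14}, the $\rho_x$ glue to a continuous $n$-dimensional determinant of $\Gamma_{F,S}$ with values in $\T$.

For each local factor of $\T$, the residual determinant has a Noetherian universal deformation ring \cite[Props.~3.3, 3.7]{Che14}. Take its largest quotient on which the universal determinant satisfies $D^c=D^\vee\otimes\chi_p^{1-n}$, and let $\Rp$ be the product of these quotients. By \eqref{eq:charpoly}, the natural map $\Rp\to\T$ is surjective. In particular $\T$ is Noetherian.

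\section{Eigenspace Bounds}\label{sec:eigenspace}

\subsection{Two Families}
We let a parameter $Q$ tend to infinity through powers of $p$.

\begin{dfn}
The \emph{level family} is $(U,\ell)=(U_0,\log_pQ)$. It is only considered when all places of $F^+$ above $p$ split in $F$. The \emph{weight family} is $(U,\ell)=(P_Q^{\mathrm{reg}},0)$. In either case we write $\mc A_Q=\mc A(U,\ell)$ and $\Sigma^Q=\Sigma(U,\ell)$.
\end{dfn}

The weights of $P_Q$ have size $O(Q)$. There are thus $O(Q^{fn})$ of them, of which $O(Q^{fn-1})$ are not regular. Weyl's dimension formula gives $\dim V_\lambda\ll Q^u$ for each. Since $g=fn+2u$, we get
\begin{equation}\label{eq:PQ}
\dim P_Q\ll Q^g,\qquad\dim P_Q^{\mathrm{sing}}\ll Q^{g-1}.
\end{equation}
Consequently, in both families,
\begin{equation}\label{eq:family}
\dim\mc A_Q\ll Q^g,\qquad U\subset P_k\text{ for some }k\ge1\text{ with }kp^\ell\ll Q .
\end{equation}

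\subsection{Single Eigensystems}

\begin{prop}\label{prop:eigenspace}
In both families, $\mu(x)\ll Q^{u+\eps}$ for all $x\in\Sigma^Q$.
\end{prop}

\begin{proof}
Write $K'_v$ for the factor of $K^pK(\ell)$ at $v$. By \eqref{eq:complex} and Theorem \ref{thm:BC},
\[
\mu(x)\le\dim\pi_\infty\cdot\prod_{v\in S}\sum_{\pi_v}\dim\pi_v^{K'_v},
\]
where $\pi_\infty$ is determined by $\Pi_x$ and $\pi_v$ runs over the packet of $\Pi_{x,v}$. At a place where $K'_v$ does not depend on $Q$, the sum is $O(1)$ by uniform admissibility \cite{Ber74}. In the weight family this covers all $v\in S$, and $\dim\pi_\infty\ll Q^u$.

In the level family, $\dim\pi_\infty\ll1$. At $v\mid p$, with ramification index $e_v$ over $\Q_p$, the packet is a singleton and $K'_v$ is the principal congruence subgroup of level $e_v(a+\ell)$. Theorem \ref{thm:DGM} bounds the contribution of these places by a constant times
\[
\prod_{v\mid p}q_v^{e_v\ell(n(n-1)/2+\eps)}=Q^{u+f\eps}.\qedhere
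\]
\end{proof}

\subsection{Irreducible Components}

\begin{prop}\label{prop:mass}
Let $Z$ be an irreducible component of $\Spec\T$. In both families, for $Q$ large,
\[
\sum_{x\in\Sigma^Q\cap Z}\mu(x)\gg Q^g .
\]
\end{prop}

\begin{proof}
Let $\mf p$ be the minimal prime defining $Z$. As $\T$ is Noetherian, there is a nonzero $t\in\T$ with $t\mf p=0$. Any $x$ with $x(t)\neq0$ lies on $Z$, so the sum is at least the rank of $t$ on $W(U,\ell)^h$. This is at least the rank on $W(U,\ell)$ of a nonzero matrix entry $\phi\in\Lambda$ of $t$. In the level family, Lemma \ref{lem:basic}(3) finishes the proof.

In the weight family, rescale $\phi$ so that it is nonzero modulo $p$. Let $\ell'$ be maximal with $N^2p^{a+\ell'}\le Q$, and consider the lattice $L'=(P_Q\otimes\Q_p)\cap C(K,\Z_p)$. Then $L'/pL'$ is a submodule of $C(K,\F_p)$.

The $\F_p$-valued functions on $\Z/p^j$ are spanned by the binomial coefficients $\binom yi$ with $i<p^j$. Since $K/K(\ell')$ embeds in $M_N(\Z/p^{a+\ell'})$, every $\F_p$-valued function on it is the reduction of an integer-valued polynomial of degree at most $N^2p^{a+\ell'}$ in the matrix entries. Thus $L'/pL'$ contains $C(K/K(\ell'),\F_p)$.

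By Lemma \ref{lem:iwasawa}(2), the rank of $\phi$ on $P_Q\otimes\Q_p$ is therefore $\gg p^{g\ell'}\gg Q^g$. By \eqref{eq:PQ}, the same holds on the summand $P_Q^{\mathrm{reg}}\otimes\Q_p$.
\end{proof}

Combining the two propositions gives
\begin{equation}\label{eq:many}
|\Sigma^Q\cap Z|\gg Q^{b-\eps}.
\end{equation}

\section{Linear Independence of Eigensystems}\label{sec:independence}

\subsection{Conductors and $L$-functions}

\begin{lem}\label{lem:conductor}
In both families, the analytic conductor of $\Pi_x$ is $Q^{O(1)}$ for all $x\in\Sigma^Q$.
\end{lem}

\begin{proof}
The archimedean parameters of $\Pi_x$ are $O(Q)$, and $\Pi_x$ is unramified outside $S$.

Suppose that the level at $v\in S$ is independent of $Q$. Up to unramified twist, only finitely many discrete series of Levi subgroups induce to representations with vectors of that level \cite[Thm VIII.1.2]{Wal03}. The parameter of the tempered representation $\pi_v$ is that of its inducing datum. Hence the conductor of $\Pi_{x,v}$ is bounded.

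It remains to consider $w\mid p$ in the level family. Here $\Pi_{x,w}$ has a vector of principal level $m=e_v(a+\ell)$, so it has depth at most $m-1$. It is induced from discrete series that also have depth at most $m-1$. Its conductor exponent is therefore at most $nm$ by \cite{LR03}.
\end{proof}

We use the following properties of finite Rankin--Selberg $L$-functions. The upper bound is the convexity bound combined with \cite{BH97}, and the lower bound is due to Brumley. Conjugate self-dual representations have central characters trivial on $\mathbb R_{>0}$, so no poles occur away from $s=1$.

\begin{thm}[{\cite{Bru06,Bru13}}]\label{thm:RS}
There is a constant $A_0=A_0(n,F)$ such that the following holds. Let $\sigma,\sigma'$ be everywhere tempered, conjugate self-dual cuspidal representations over $F$, of degree at most $n$ and analytic conductor at most $C$. Put $\delta=1$ if $\sigma\cong\sigma'$ and $\delta=0$ otherwise. Then $(s-1)^\delta L(s,\sigma\times\tilde\sigma')$ is entire. It is $O((C(1+|s|))^{A_0})$ for $3/4\le\Re s\le2$, and its value at $s=1$ has absolute value $\gg C^{-A_0}$.
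\end{thm}

\subsection{Hecke Operators of Small Norm}

\begin{prop}\label{prop:independence}
There is a constant $A$ such that, in both families and for $Q$ large, the functions $\mf a\mapsto x(T_{\mf a})$ with $x\in\Sigma^Q$ are linearly independent on the set of squarefree products $\mf a$ of good primes with $\Nm\mf a\le Q^A$.
\end{prop}

\begin{proof}
Write $x(T_{\mf a})=(\Nm\mf a)^{(n-1)/2}\lambda_x(\mf a)$. Then $\lambda_x$ is multiplicative, and $\lambda_x(w)$ is the sum of the Satake parameters of $\Pi_{x,w}$. For $x,x_0\in\Sigma^Q$, define $H$ by
\[
\sum_{\mf a}\lambda_x(\mf a)\overline{\lambda_{x_0}(\mf a)}(\Nm\mf a)^{-s}=L(s,\Pi_x\times\tilde\Pi_{x_0})H(s).
\]
By temperedness, the inverse of each local $L$-factor is a product of at most $n^2$ terms $1-\alpha q_w^{-s}$ with $|\alpha|\le1$. The Euler factor of $H$ at a good place is thus $1+O(q_w^{-2\Re s})$. At any other place it is the inverse of the local $L$-factor, and $q_w=q_v^2$ unless $w$ lies over $S$. Hence $H$ is holomorphic and uniformly bounded for $\Re s\ge3/4$. When $x=x_0$, all its Euler factors at $s=1$ are bounded away from zero, so $|H(1)|\gg1$.

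Put $Y=Q^A$, and suppose that $\sum_xc_x\lambda_x(\mf a)=0$ for all $\Nm\mf a\le Y$, with the $c_x$ not all zero. Rescale so that $c_{x_0}=1$ and $|c_x|\le1$ for all $x$. Let $r$ be the number of cuspidal constituents of $\Pi_{x_0}$. Then $L(s,\Pi_x\times\tilde\Pi_{x_0})$ has a pole of order exactly $r$ at $s=1$ if $x=x_0$. Otherwise the order is at most $r-1$, because two isobaric sums of degree $n$ that share all $r$ constituents coincide.

For each possible $r$, fix $\omega\in C_c^\infty((0,1))$ whose Mellin transform vanishes to order exactly $r-1$ at $s=1$. Apply Mellin inversion and shift the contour to $\Re s=3/4$. Lemma \ref{lem:conductor} and Theorem \ref{thm:RS} give a constant $A_1$, independent of $A$, such that
\[
\sum_{\mf a}\lambda_x(\mf a)\overline{\lambda_{x_0}(\mf a)}\,\omega(\Nm\mf a/Y)=\eta_xY+O(Q^{A_1}Y^{3/4}),
\]
where $\eta_x=0$ for $x\ne x_0$ and $|\eta_{x_0}|\gg Q^{-A_1}$. Multiply by $c_x$ and sum over $x$. The left side vanishes and $|\Sigma^Q|\ll Q^g$, so
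\[
Q^{-A_1}Y\ll Q^{g+A_1}Y^{3/4}.
\]
This fails for large $Q$ once $A>4(g+2A_1)$.
\end{proof}

\section{Interpolation Determinants and the Lower Bound}\label{sec:determinant}

\subsection{Eigensystems on a Closed Subset}
A component of $\Spec\T$ need not be compatible with the action of $\Gal(\overline\Q/\Q)$ on eigensystems. The next estimate therefore involves both the points on a given closed subset and a Galois-stable set containing them.

\begin{prop}\label{prop:determinant}
Let $\mf p$ be a prime of $\T$ not containing $p$, with $\dim\T/\mf p=d+1$. In either family and for $Q$ large, let $\Sigma'\subset\Sigma^Q$ be a Galois-stable set of size $m$, and suppose that exactly $s$ of its elements vanish on $\mf p$. If $d=0$, then $s\ll1$. If $d\ge1$, then
\[
s^{1+1/d}\ll m\,Q\log Q .
\]
\end{prop}

\begin{proof}
The ring $B=\T/\mf p$ is a complete Noetherian local domain with finite residue field. Extend $p$ to a system of parameters $p,z_1,\dots,z_d$. Then $B$ is a finite module over $\Z_p[[z_1,\dots,z_d]]$; choose generators $\beta_1,\dots,\beta_\nu$. If $d=0$, there are at most $\nu$ homomorphisms $B\to\overline\Z_p$. We may thus assume that $d\ge1$ and, since $m\ge s$, that $s\ge2\nu$.

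By Proposition \ref{prop:independence}, there are ideals $\mf a_1,\dots,\mf a_m$ of norm at most $Q^A$ such that
\[
\Delta=\det\big(x(T_{\mf a_i})\big)_{1\le i\le m,\;x\in\Sigma'}\ne0 .
\]
We estimate $v_p(\Delta)$ from both sides.

\emph{Upper bound.} Take $k$ as in \eqref{eq:family} and put $\Delta'=\Delta\prod_i(\Nm\mf a_i)^k$. By Lemma \ref{lem:basic}(1), $\Delta'$ is an algebraic integer with $|\Delta'|\le m!\,Q^{A(k+n)m}$. The Galois group permutes the columns of the matrix, so $(\Delta')^2$ is a nonzero rational integer. As $m\ll Q^g$,
\begin{equation}\label{eq:up}
v_p(\Delta)\le v_p(\Delta')\le\log_p|\Delta'|\ll mk\log Q .
\end{equation}

\emph{Lower bound.} Let $x_1,\dots,x_s$ be the elements of $\Sigma'$ that factor through $B$. Expand $\Delta$ along the corresponding columns. All entries of the matrix lie in $\overline\Z_p$, so it is enough to bound from below the valuation of a minor $\det(x_j(t_i))_{i,j\le s}$ with $t_i\in B$.

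Each $t_i$ is a convergent $\Z_p$-linear combination of the elements $\beta_ez^\alpha$, where $1\le e\le\nu$ and $\alpha\in\Z_{\ge0}^d$. By multilinearity, the minor is a convergent $\Z_p$-linear combination of determinants
\begin{equation}\label{eq:monomial}
\det\big(x_j(\beta_{e_i}z^{\alpha_i})\big)_{i,j\le s}.
\end{equation}
Such a determinant vanishes unless the pairs $(e_i,\alpha_i)$ are distinct. Put $y=\lfloor(s/2\nu)^{1/d}\rfloor\ge1$. There are at most $\nu y^d\le s/2$ pairs with $|\alpha|<y$. So in a nonzero determinant \eqref{eq:monomial}, at least $s/2$ rows have $|\alpha_i|\ge y$.

The elements $z_1,\dots,z_d$ lift to the Jacobson radical of $\T$. By Lemma \ref{lem:basic}(2), every entry in such a row has valuation at least $y/(ghp^\ell)$. Therefore
\begin{equation}\label{eq:down}
v_p(\Delta)\ge\frac{sy}{2ghp^\ell}\gg p^{-\ell}s^{1+1/d}.
\end{equation}
Since $kp^\ell\ll Q$, the proposition follows from \eqref{eq:up} and \eqref{eq:down}.
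\end{proof}

\subsection{The Dimension of a Component}

\begin{thm}\label{thm:lower}
Every irreducible component of $\Spec\T$ has dimension at least $1+b$.
\end{thm}

\begin{proof}
Let $Z$ be a component, of dimension $d+1$. Its minimal prime does not contain $p$, since $\T$ is $p$-torsion-free. Use the level family if all places above $p$ split in $F$, and the weight family otherwise.

Divide $\Sigma^Q$ into $O(\log Q)$ classes according to the dyadic size of $\mu(x)$. Each class is Galois-stable. By Proposition \ref{prop:mass}, there is a class
\[
\Sigma'=\{x\in\Sigma^Q: M\le\mu(x)<2M\}
\]
for which $s=|\Sigma'\cap Z|$ satisfies $sM\gg Q^g/\log Q$. Its size $m$ satisfies $mM\le\dim\mc A_Q\ll Q^g$, and Proposition \ref{prop:eigenspace} gives $M\ll Q^{u+\eps}$. Hence
\[
m\ll s\log Q,\qquad s\gg Q^{b-2\eps}.
\]
In particular $s$ is unbounded, so $d\ge1$. Proposition \ref{prop:determinant} now gives $s^{1/d}\ll Q(\log Q)^2$. Letting $Q\to\infty$ shows that $b-2\eps\le d$ for every $\eps>0$.
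\end{proof}

\section{Selmer Groups and the Upper Bound}\label{sec:upper}

Throughout this section, $v_0=w_0\bar w_0$ is a place of $F^+$ above $p$ that splits in $F$.

\subsection{Irreducible Points}

\begin{lem}\label{lem:nonzero}
For every good $w$, the operator $T=T_w^{(1)}$ is not a zero divisor in $\T$.
\end{lem}

\begin{proof}
Suppose that $Tt=0$ with $t\ne0$. Apply Lemma \ref{lem:basic}(3), with $U$ the constant functions, to a nonzero entry of $t$. The kernel of $T$ on $C(\mc X/K(\ell),\C)$ then has dimension at least $(1-o(1))p^{g\ell}$. Let $\nu_\ell$ be the probability measure counting the eigenvalues of $T^*T$ on this space. We obtain $\liminf\nu_\ell(\{0\})\ge1/h$.

Let $\phi$ be a spherical function at the place $v$ below $w$, extended by the indicator function of the level away from $v$. Its trace on $C(\mc X/K(\ell),\C)$ is
\[
p^{g\ell}\sum_{i=1}^h\sum_{\gamma\in\G(\Q)}\phi(y_i^{-1}\gamma y_i),
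\]
because $K(\ell)$ is normal in $K$. Finitely many $\gamma$ contribute when $\ell=0$, and only $\gamma=1$ contributes when $\ell$ is large. The normalized trace is then $\phi(1)$.

The measures $\nu_\ell$ are supported in a fixed interval, so they converge weakly to the image of the spherical Plancherel measure under $q_w^{n-1}|z_1+\dots+z_n|^2$, where the $z_i$ are the Satake parameters. The Plancherel measure is absolutely continuous on the torus $|z_i|=1$ \cite{Mac71}. The limit therefore has no atom at $0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:irreducible}
Every irreducible component $Z$ of $\Spec\T$ contains an eigensystem $x$ of regular weight such that $\Pi_x$ is cuspidal and $\rho_x$ is irreducible on $\Gal(\overline F/F(\zeta_{p^\infty}))$.
\end{prop}

\begin{proof}
There are finitely many nontrivial characters $\chi$ of $\Gal(F(\zeta_{p^\infty})/F)$ with $\chi^n=1$. For each, choose a good prime $w_\chi$ at whose Frobenius $\chi\ne1$. Let $t\ne0$ annihilate the minimal prime of $Z$, and put $t'=t\prod_\chi T_{w_\chi}^{(1)}$. By Lemma \ref{lem:nonzero}, $t'\ne0$.

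For $\ell\ge1$, the factor of $K(\ell)$ at $v_0$ is $1+\varpi^mM_n(\mc O_{w_0})$ with $m\ge2$. Put $J=1+\varpi^{m-1}M_n(\mc O_{w_0})\subset K$. The characters of $J$ trivial on this factor are parameterized by $M_n(\F_{q_{w_0}})$. Call such a character \emph{elliptic} if its matrix has irreducible characteristic polynomial. An irreducible representation of $\GL_n(F_{w_0})$ containing an elliptic character is supercuspidal \cite{Cy84}.

Let $C^{\mathrm{ell}}\subset C(K/K(\ell),\overline\Q_p)$ be the sum of the elliptic eigenspaces for right translation by $J$. It is stable under $\Lambda$. Its dimension is a positive proportion of $p^{g\ell}$, and the proportion does not depend on $\ell$. By Lemma \ref{lem:basic}(3), for large $\ell$ a nonzero entry of $t'$ does not annihilate $C^{\mathrm{ell}}\otimes U_0$. So some eigensystem $x$ occurring in $(C^{\mathrm{ell}}\otimes U_0)^h$ has $x(t')\ne0$, and in particular lies on $Z$.

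Under \eqref{eq:complex} and \eqref{eq:padic}, the space $(C^{\mathrm{ell}}\otimes U_0)^h$ is the sum of the elliptic eigenspaces for the action of $J$ on the $\pi^\infty$. Thus $\Pi_{x,w_0}$ is supercuspidal. It follows that $\Pi_x$ is cuspidal and, by Theorem \ref{thm:BC}(3), that $\rho_x$ is irreducible.

Suppose that $\rho_x$ becomes reducible over $F(\zeta_{p^\infty})$. The endomorphisms of the restriction form a semisimple representation of the abelian group $\Gal(F(\zeta_{p^\infty})/F)$. This representation has dimension greater than one and contains the trivial character exactly once. Hence $\rho_x\cong\rho_x\otimes\chi$ for a nontrivial $\chi$, and taking determinants gives $\chi^n=1$. The Frobenius at $w_\chi$ then has trace zero, so $x(T_{w_\chi}^{(1)})=0$. This contradicts $x(t')\ne0$.
\end{proof}

\subsection{Tangent Spaces}
For $x$ as in Proposition \ref{prop:irreducible}, the isomorphism $\rho_x^c\cong\rho_x^\vee\otimes\chi_p^{1-n}$ extends $\ad\rho_x$ to a representation of $\Gamma_{F^+,S}$, as in \cite{NT23}. With this action, $H^1(\Gamma_{F^+,S},\ad\rho_x)$ is the subspace of $H^1(\Gamma_{F,S},\ad\rho_x)$ classifying polarized first-order deformations. We use Thorne's extension of a theorem of Newton--Thorne.

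\begin{thm}[{\cite{Tho22}}]\label{thm:selmer}
Let $\Pi$ be a regular algebraic, conjugate self-dual cuspidal representation of $\GL_n(\A_F)$, with $p$-adic Galois representation $\rho$. If $\rho$ is irreducible on $\Gal(\overline F/F(\zeta_{p^\infty}))$, then the Bloch--Kato Selmer group $H^1_f(F^+,\ad\rho)$ vanishes.
\end{thm}

\begin{thm}\label{thm:upper}
Every irreducible component of $\Spec\T$ has dimension $1+b$ and is an irreducible component of $\Spec\Rp$.
\end{thm}

\begin{proof}
Let $Z$ be a component, of dimension $d+1$. Choose $x$ on $Z$ by Proposition \ref{prop:irreducible}, and write $V=\ad\rho_x$. By Theorem \ref{thm:selmer}, there is an injection
\[
H^1(\Gamma_{F^+,S},V)\hookrightarrow\bigoplus_{v\in S}H^1(F_v^+,V)/H^1_f(F_v^+,V).
\]
For $w\mid v$, the representation $\Pi_{x,w}$ is generic. Theorem \ref{thm:BC}(3) and \cite[Lem.~1.3.2]{BLGGT} then give $H^0(F_w,V(1))=0$, so $H^2(F_v^+,V)=0$ by local duality.

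By the local Euler characteristic formula, the summand at $v\nmid p$ vanishes. At $v\mid p$, that formula and the dimension formula of \cite[Cor.~3.8.4]{BK90} show that the summand has the dimension of $\mathrm{Fil}^0D_{\mathrm{dR}}(V)$. This is $[F_v^+:\Q_p]\,n(n+1)/2$, since the Hodge--Tate weights of $\rho_x$ are distinct. Summing over $v$ gives
\[
\dim H^1(\Gamma_{F^+,S},V)\le b .
\]

Let $R_x$ be the localization of $\Rp$ at the kernel of $x$. As $\rho_x$ is absolutely irreducible, a first-order deformation of its determinant comes from a unique deformation of $\rho_x$ \cite[Thm 2.22]{Che14}. The tangent space of $R_x$ therefore embeds in $H^1(\Gamma_{F^+,S},V)$, and $\dim R_x\le b$.

Let $\mf P\subset\Rp$ be the prime defining $Z$. The ring $\Rp/\mf P$ is a complete local domain of dimension $d+1$, and its quotient by the kernel of $x$ has dimension one. Hence $R_x/\mf PR_x$ has dimension $d$. By Theorem \ref{thm:lower}, $b\le d\le\dim R_x\le b$. Thus $d=b$, and $\mf P$ is a minimal prime.
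\end{proof}

We can now return to the count of eigensystems.

\begin{cor}\label{cor:count}
Suppose that all places above $p$ split in $F$, and consider the level family. For each irreducible component $Z$ of $\Spec\T$ and $Q$ large,
\[
Q^{b-\eps}\ll|\Sigma^Q\cap Z|\ll(Q\log Q)^b .
\]
A proper closed subset of $Z$ contains $O(Q^{b-1/b+\eps})$ points of $\Sigma^Q$.
\end{cor}

\begin{proof}
The lower bound is \eqref{eq:many}. Put $m=|\Sigma^Q|$. There are finitely many components, so one of them contains $\gg m$ points of $\Sigma^Q$. It has $d=b$ by Theorem \ref{thm:upper}. Proposition \ref{prop:determinant} with $\Sigma'=\Sigma^Q$ gives $m\ll(Q\log Q)^b$, which proves the upper bound.

For the last claim, it suffices to treat an irreducible proper closed subset on which $p$ does not vanish. It has dimension $d+1$ with $d\le b-1$. By Proposition \ref{prop:determinant}, the number of points of $\Sigma^Q$ on it is $\ll(mQ\log Q)^{(b-1)/b}\ll Q^{b-1/b+\eps}$.
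\end{proof}

\begin{thebibliography}{AGIKMS}

\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.

\bibitem[All16]{All16} P. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).

\bibitem[All19]{All19} P. Allen, \emph{On automorphic points in polarized deformation rings}, Amer. J. Math. 141 (2019).

\bibitem[Ber74]{Ber74} J. Bernstein, \emph{All reductive $p$-adic groups are tame}, Funct. Anal. Appl. 8 (1974).

\bibitem[BH97]{BH97} C. Bushnell, G. Henniart, \emph{An upper bound on conductors for pairs}, J. Number Theory 65 (1997).

\bibitem[BK90]{BK90} S. Bloch, K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

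\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem[B\"oc01]{Boc01} G. B\"ockle, \emph{On the density of modular points in universal deformation spaces}, Amer. J. Math. 123 (2001).

\bibitem[BP89]{BP89} E. Bombieri, J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).

\bibitem[Bru06]{Bru06} F. Brumley, \emph{Effective multiplicity one on $\GL_N$ and narrow zero-free regions for Rankin--Selberg $L$-functions}, Amer. J. Math. 128 (2006).

\bibitem[Bru13]{Bru13} F. Brumley, appendix to E. Lapid, \emph{On the Harish-Chandra Schwartz space of $G(F)\backslash G(\A)$}, in Automorphic representations and $L$-functions, Tata Inst. Fund. Res., 2013.

\bibitem[Car12]{Car12} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

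\bibitem[Car14]{Car14} A. Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).

\bibitem[Che11]{Che11} G. Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem[Che14]{Che14} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in Automorphic forms and Galois representations I, Cambridge Univ. Press, 2014.

\bibitem[Cy84]{Cy84} H. Carayol, \emph{Repr\'esentations cuspidales du groupe lin\'eaire}, Ann. Sci. \'Ec. Norm. Sup\'er. 17 (1984).

\bibitem[CZ]{CZ} R. Chen, J. Zou, \emph{Arthur's multiplicity formula for even orthogonal and unitary groups}, J. Eur. Math. Soc. 27, 4769--4843.

\bibitem[DDMS]{DDMS} J. Dixon, M. du Sautoy, A. Mann, D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

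\bibitem[DGM25]{DGM25} R. Dalal, M. Gerbelli-Gauthier, S. Marshall, \emph{Uniform bounds and uncertainty for asymptotics of representations of $p$-adic $\GL_N$}, arXiv:2511.11063.

\bibitem[DK00]{DK00} W. Duke, E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000).

\bibitem[DPS23]{DPS23} G. Dospinescu, V. Pa\v sk\=unas, B. Schraen, \emph{Gelfand--Kirillov dimension and the $p$-adic Jacquet--Langlands correspondence}, J. Reine Angew. Math. 801 (2023).

\bibitem[Eme14]{Eme14} M. Emerton, \emph{Completed cohomology and the $p$-adic Langlands program}, Proc. ICM Seoul 2014, vol. II.

\bibitem[EP20]{EP20} M. Emerton, V. Pa\v sk\=unas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. 7 (2020).

\bibitem[GM98]{GM98} F. Gouv\^ea, B. Mazur, \emph{On the density of modular representations}, in Computational perspectives on number theory, Amer. Math. Soc., 1998.

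\bibitem[GN22]{GN22} T. Gee, J. Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022).

\bibitem[Har79]{Har79} M. Harris, \emph{$p$-adic representations arising from descent on abelian varieties}, Compositio Math. 39 (1979); correction, ibid. 121 (2000).

\bibitem[HB02]{HB02} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. 155 (2002).

\bibitem[HD26]{HD26} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[HMS22]{HMS22} E. Hellmann, C. Margerin, B. Schraen, \emph{Density of automorphic points in deformation rings of polarized global Galois representations}, Duke Math. J. 171 (2022).

\bibitem[HS22]{HS22} V. Hernandez, B. Schraen, \emph{The infinite fern in higher dimensions}, preprint, 2022.

\bibitem[KMSW14]{KMSW14} T. Kaletha, A. M\'inguez, S. W. Shin, P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.

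\bibitem[LR03]{LR03} J. Lansky, A. Raghuram, \emph{On the correspondence of representations between $\GL(n)$ and division algebras}, Proc. Amer. Math. Soc. 131 (2003).

\bibitem[Mac71]{Mac71} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, 1971.

\bibitem[Mok15]{Mok15} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

\bibitem[MS19]{MS19} S. Marshall, S. W. Shin, \emph{Endoscopy and cohomology in a tower of congruence manifolds for $U(n,1)$}, Forum Math. Sigma 7 (2019).

\bibitem[NT23]{NT23} J. Newton, J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).

\bibitem[Shi24]{Shi24} S. W. Shin, \emph{Weak transfer from classical groups to general linear groups}, Essent. Number Theory 3 (2024).

\bibitem[Sor26]{Sor26} R. Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.

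\bibitem[Tho22]{Tho22} J. Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, Pure Appl. Math. Q. 18 (2022).

\bibitem[Wal03]{Wal03} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).

\end{thebibliography}

\end{document}
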